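\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Psep}{P_{\mathrm{sep}}}
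\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimp}{dim_P}
\DeclareMathOperator{\dimm}{dim_M}
\DeclareMathOperator{\diml}{dim_L}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Spectra on self-affine sets with overlaps]{Birkhoff and Lyapunov spectra on self-affine sets with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For self-affine sets in $\R^d$ with Zariski dense linear parts, we determine the Birkhoff spectrum of continuous potentials and the Lyapunov spectrum on their whole range, without any separation condition. In particular, the Hausdorff and Minkowski dimensions of every such set coincide.
\end{abstract}

\maketitle

\section{Introduction}

Consider the left shift $\sigma$ on $\Sigma=\{1,\ldots,N\}^\N$ and a continuous potential $\Phi\colon\Sigma\to\R^M$, and write $S_n\Phi=\sum_{k=0}^{n-1}\Phi\circ\sigma^k$. By Birkhoff's theorem, each ergodic measure is carried by one of the level sets
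$$
E_\Phi(\alpha)=\{\iii\in\Sigma:\lim_{n\to\infty}\tfrac1nS_n\Phi(\iii)=\alpha\}.
$$
Multifractal analysis asks how large these sets are. Their topological entropy is given by a conditional variational principle; see Fan, Feng, and Wu \cite{FFW} and Takens and Verbitskiy \cite{TV}. If $\pi\colon\Sigma\to X$ codes the attractor of an iterated function system, then one can also ask for the Birkhoff spectrum $\alpha\mapsto\dimh(\pi E_\Phi(\alpha))$. For separated conformal systems, it was found by Barreira and Saussol \cite{BSa}, Feng, Lau, and Wu \cite{FLW}, and Olsen \cite{Olsen}.

We are concerned with affine systems. Here the Lyapunov exponents are in general not Birkhoff averages, and their level sets define a second spectrum, the Lyapunov spectrum. Barral and Mensi \cite{BaMe} and Reeve \cite{Reeve} treated Birkhoff averages on carpets, while Jordan and Simon \cite{JS} and K\"aenm\"aki and Reeve \cite{KR} worked with generic translations. B\'ar\'any, Jordan, K\"aenm\"aki, and Rams \cite{BJKR} calculated both spectra for strongly irreducible planar systems satisfying the strong open set condition. Their formulas hold in the interior of the range, and also where the two Lyapunov exponents agree. Recently, B\'ar\'any and Mohammadpour \cite{BM} obtained the interior of the Lyapunov spectrum for typical tuples of matrices, in $\R^3$ under the strong open set condition and in $\R^d$ for almost all translations under a norm condition.

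The case $\Phi=0$ is already the problem of finding $\dimh(X)$. For Zariski dense linear parts and under the strong open set condition, $\dimh(X)$ is the affinity dimension. This is due to B\'ar\'any, Hochman, and Rapaport \cite{BHR} for $d=2$, to Rapaport \cite{Ra} and Morris and Sert \cite{MSe} for $d=3$, and to Li, Pan, and Zhang \cite{LPZ} for all $d$. Hochman and Rapaport \cite{HR} showed that exponential separation suffices in the plane. In higher dimensions, Rapaport \cite{Ra} reduced the exponentially separated case to a factorization property of the Furstenberg flag, which he left open. With no separation at all, B\'ar\'any, K\"aenm\"aki, and Kolossv\'ary \cite{BKK} proved that the Hausdorff and Minkowski dimensions of $X$ agree when its upper Minkowski dimension is at most one.

In this paper, we remove three restrictions from the main theorems of \cite{BJKR}: the ambient dimension is arbitrary, $\alpha$ may lie on the boundary, and no separation is assumed. Overlaps are accounted for by a pressure which counts only maps that are far apart in the affine group. The results are stated in Section~\ref{sec:main} and the upper bound is proved in Section~\ref{sec:upper}. The lower bound has three steps. In Section~\ref{sec:bern}, we verify Rapaport's factorization property whenever the Lyapunov exponents avoid finitely many quadrics. In Section~\ref{sec:subsys}, we find large exponentially separated subsystems with such exponents inside an arbitrary system. In Section~\ref{sec:lower}, we concatenate these subsystems without losing dimension, which gives access to the boundary. The main theorems are deduced in Section~\ref{sec:spectra}.

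\section{Main results}\label{sec:main}

\subsection{Notation}

Let $d\ge2$. An \emph{affine IFS} on $\R^d$ is a tuple $\Theta=(f_1,\ldots,f_N)$ of maps $f_i(x)=A_ix+v_i$ with $A_i\in GL_d(\R)$ and $\|A_i\|<1$. Let $\Sigma_n$ be the set of words of length $n$ and $\Sigma_*$ the set of all finite words. We write $|\iii|$ for the length, $\iii|_n$ for the prefix of length $n$, and $[\iii]$ for the cylinder set. For $\iii=i_1\cdots i_n$, put $f_\iii=f_{i_1}\circ\cdots\circ f_{i_n}$ and $A_\iii=A_{i_1}\cdots A_{i_n}$. The canonical projection is $\pi(\iii)=\lim_nf_{\iii|_n}(0)$, and $X=\pi(\Sigma)$ is the self-affine set.

We call $\Theta$ \emph{Zariski dense} if $\{A_\iii:\iii\in\Sigma_*\}$ is Zariski dense in $GL_d(\R)$. For $d=2$ this is the assumption of \cite{BJKR}, that the matrices are strongly irreducible and, once normalized, generate a group which is not relatively compact. Indeed, the Zariski closure then contains $SL_2(\R)$, and the determinant takes infinitely many values on it. We always exclude the trivial case where the maps have a common fixed point, in which $X$ is a singleton. A set $W\subset\Sigma_n$ is identified with the IFS $(f_\iii)_{\iii\in W}$.

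Affine maps are viewed as $(d+1)\times(d+1)$ matrices with the operator norm. The system $\Theta$ is \emph{exponentially separated} if there is $c>0$ such that $\|f_\iii-f_\jjj\|\ge c^n$ for all $n$ and all distinct $\iii,\jjj\in\Sigma_n$. Such a system generates a free semigroup; see \cite[Section 2.2]{BKK}.

Denote the singular values of $A_\iii$ by $e^{-\kappa_1(\iii)}\ge\cdots\ge e^{-\kappa_d(\iii)}$ and let $\kappa=(\kappa_1,\ldots,\kappa_d)$. There are $0<\lambda_-\le\lambda_+$ such that adding a letter to either end of a word increases each $\kappa_j$ by an amount in $[\lambda_-,\lambda_+]$. For $q\in\R^d$ and $s\in[0,d]$, set
$$
\psi^q(\iii)=e^{-\la q,\kappa(\iii)\ra},\qquad s'(s)=(1,\ldots,1,s-\lfloor s\rfloor,0,\ldots,0)\in\R^d,\qquad \fii^s=\psi^{s'(s)},
$$
where $s'(s)$ begins with $\lfloor s\rfloor$ ones. For $h\ge0$ and $\xi\in(0,\infty)^d$, let
$$
\fs(h,\xi)=\max\{s\in[0,d]:\la s'(s),\xi\ra\le h\}.
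$$

Let $\MM_\sigma(\Sigma)$ and $\EE_\sigma(\Sigma)$ be the sets of invariant and of ergodic probability measures. A measure $\mu\in\MM_\sigma(\Sigma)$ has entropy $h(\mu)$, Lyapunov exponents $\chi(\mu)=\lim_n\frac1n\int\kappa(\iii|_n)\dd\mu(\iii)$, and Lyapunov dimension $\diml(\mu)=\fs(h(\mu),\chi(\mu))$. Note that we truncate the Lyapunov dimension at $d$. A probability vector $p$ on $\Sigma_n$ defines an $n$-step Bernoulli measure $\nu_p$ and an ergodic measure $\mu_p=\frac1n\sum_{k=0}^{n-1}\nu_p\circ\sigma^{-k}$. The measure $\pi_*\mu_p$ is a finite convex combination of affine images of $\pi_*\nu_p$, so the two have the same dimension.

The level sets of the Lyapunov exponents are
$$
E_\chi(\alpha)=\{\iii\in\Sigma:\lim_{n\to\infty}\tfrac1n\kappa(\iii|_n)=\alpha\}.
$$
Let $\PP(\Phi)$ and $\PP(\chi)$ be the sets of $\alpha$ for which $E_\Phi(\alpha)$ and $E_\chi(\alpha)$, respectively, are non-empty. Let $G_\mu$ be the set of $\iii$ for which $\frac1n\sum_{k=0}^{n-1}\delta_{\sigma^k\iii}\to\mu$, and $D_\Phi$ the set where $\frac1nS_n\Phi$ diverges. We write $\dimp$ and $\dimm$ for the packing and Minkowski dimensions, and $\htop$ for the topological entropy of Bowen \cite{Bowen}.

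A set $W\subset\Sigma_n$ is \emph{$\delta$-separated} if
$$
\|f_\iii^{-1}f_\jjj-\Id\|\ge\delta\qquad\text{for all distinct }\iii,\jjj\in W,
$$
and \emph{separated} if it is $\frac12$-separated. For a continuous $\phi\colon\Sigma\to\R$, the \emph{separated pressure} is
$$
\Psep(\log\psi^q+\phi)=\limsup_{n\to\infty}\tfrac1n\log\max_W\sum_{\iii\in W}\psi^q(\iii)\sup_{\jjj\in[\iii]}e^{S_n\phi(\jjj)},
$$
where the maximum is over all separated $W\subset\Sigma_n$. Taking $W=\Sigma_n$ instead gives the usual pressure $P$.

\subsection{Main theorems}

\begin{theorem}[Birkhoff spectrum]\label{thm:birkhoff}
Let $\Theta$ be a Zariski dense affine IFS on $\R^d$ without a common fixed point, and let $\Phi\colon\Sigma\to\R^M$ be continuous. Then $\PP(\Phi)$ is compact and convex, and for every $\alpha\in\PP(\Phi)$,
\begin{align*}
\dimh(\pi E_\Phi(\alpha))&=\dimp(\pi E_\Phi(\alpha))\\
&=\sup\{s\in[0,d]:\inf_{q\in\R^M}\Psep(\log\fii^s+\la q,\Phi-\alpha\ra)\ge0\}\\
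&=\lim_{\eps\downarrow0}\sup\{\dimh(\pi_*\mu):\mu\in\EE_\sigma(\Sigma),\ |\textstyle\int\Phi\dd\mu-\alpha|\le\eps\}.
\end{align*}
In the relative interior of $\PP(\Phi)$, the spectrum is continuous and the last formula holds with $\eps=0$. If $M=1$, then the spectrum is continuous on all of $\PP(\Phi)$.
\end{theorem}

\begin{theorem}[Lyapunov spectrum]\label{thm:lyapunov}
Let $\Theta$ be a Zariski dense affine IFS on $\R^d$ without a common fixed point. Then $\PP(\chi)$ is compact and convex, and for every $\alpha\in\PP(\chi)$,
\begin{align*}
\dimh(\pi E_\chi(\alpha))&=\dimp(\pi E_\chi(\alpha))\\
&=\sup\{s\in[0,d]:\inf_{q\in\R^d}\{\Psep(\log\psi^{s'(s)-q})-\la q,\alpha\ra\}\ge0\}\\
&=\lim_{\eps\downarrow0}\sup\{\dimh(\pi_*\mu):\mu\in\EE_\sigma(\Sigma),\ |\chi(\mu)-\alpha|\le\eps\}.
\end{align*}
In the relative interior of $\PP(\chi)$, the spectrum is continuous and the last formula holds with $\eps=0$.
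\end{theorem}

Under exponential separation, the answers do not depend on the translations.

\begin{theorem}[Exponential separation]\label{thm:esc}
Suppose in addition that $\Theta$ is exponentially separated. Then Theorems \ref{thm:birkhoff} and \ref{thm:lyapunov} also hold with $P$ in place of $\Psep$, and with $\diml(\mu)$ in place of $\dimh(\pi_*\mu)$. In the latter case, $\mu$ may range over either $\EE_\sigma(\Sigma)$ or $\MM_\sigma(\Sigma)$. Furthermore,
\begin{align*}
\dimh(\pi E_\Phi(\alpha))&=\max\{\diml(\mu):\mu\in\MM_\sigma(\Sigma),\ \textstyle\int\Phi\dd\mu=\alpha\},&&\alpha\in\PP(\Phi),\\
\dimh(\pi E_\chi(\alpha))&=\fs(\htop(E_\chi(\alpha)),\alpha),&&\alpha\in\PP(\chi),\\
\dimh(\pi G_\mu)&=\dimp(\pi G_\mu)=\diml(\mu),&&\mu\in\MM_\sigma(\Sigma).
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:set}
Let $\Theta$ be a Zariski dense affine IFS on $\R^d$ without a common fixed point. Then the Minkowski dimension of $X$ exists and
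$$
\dimh(X)=\dimm(X)=\sup\{s\in[0,d]:\Psep(\log\fii^s)\ge0\}.
$$
Under exponential separation, this is the minimum of $d$ and the affinity dimension. If $\Phi$ is continuous and $\PP(\Phi)$ is not a singleton, then $\dimh(\pi D_\Phi)=\dimh(X)$, with or without separation.
\end{corollary}

\subsection{Further discussion}

If the open set condition holds with a set $U\supset B(x,\delta)$, then $|f_\iii^{-1}f_\jjj(x)-x|\ge\delta$ for distinct $\iii,\jjj\in\Sigma_n$, and exponential separation follows. The strong open set condition also rules out a common fixed point. Thus Theorem~\ref{thm:esc} contains the dimension formulas of \cite[Theorems 2.1 and 2.2]{BJKR}. The statements on $D_\Phi$ and $G_\mu$ answer two questions raised in \cite[Section 2.3]{BJKR}. For Zariski dense systems, Corollary~\ref{cor:set} removes the dimension restriction from the existence result of \cite{BKK}, and it weakens the strong open set condition in \cite[Theorem 1.1]{LPZ} to exponential separation. We do not use the results of these two papers.

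On the boundary, the limit in $\eps$ in Theorem~\ref{thm:birkhoff} cannot be dropped. Let $f_1(x,y)=(x/3,y/9)$ and $f_2(x,y)=(x/3,(y+8)/9)$, and let $f_3$ be a similarity with an irrational rotation which maps $[0,1]^2$ into $(\frac12,1)\times(0,1)$. If $\Phi$ is the indicator function of $[3]$, then Theorem~\ref{thm:esc} gives $\dimh(\pi E_\Phi(0))=\log2/\log3$. However, every invariant measure with $\int\Phi\dd\mu=0$ projects into a vertical Cantor set of dimension $\log2/\log9$.

Some assumption on the matrices is necessary. The Hausdorff and Minkowski dimensions of Bedford--McMullen carpets usually differ, and there is a self-affine set in $\R^3$ with no Minkowski dimension \cite{Box}. We do not treat smaller Zariski closures, some of which are allowed in \cite{BKK,BM,LPZ,Ra}. Nor do we prove the dimension formula for every exponentially separated self-affine measure: Theorem~\ref{thm:bern} excludes certain Lyapunov exponents when $d\ge3$. This exclusion does not affect the statements above.

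\section{Upper bound}\label{sec:upper}

From now on, $\Theta$ is Zariski dense and has no common fixed point. Birkhoff averages and Lyapunov exponents will be handled together. For $\iii\in\Sigma_n$, let $\mu_\iii$ be the invariant measure on the periodic orbit of $\iii\iii\cdots$. The \emph{state} of $\iii$ is $z(\iii)=(\mu_\iii,\frac1n\kappa(\iii))$. It belongs to the compact convex set
$$
\ZZ=\MM_\sigma(\Sigma)\times\{\xi\in\R^d:\lambda_-\le\xi_1\le\cdots\le\xi_d\le\lambda_+\},
$$
which we metrize by the norm $\|(\mu,\xi)\|=\sum_{k\ge1}2^{-k}\sum_{\jjj\in\Sigma_k}|\mu([\jjj])|+\max_j|\xi_j|$. Write $\Sigma_n(z,\eps)=\{\iii\in\Sigma_n:\|z(\iii)-z\|<\eps\}$. For $\iii\in\Sigma$, let $\acc(\iii)$ be the set of accumulation points of $(z(\iii|_n))_n$. Put $z(\mu)=(\mu,\chi(\mu))$. If $\mu$ is ergodic, then $\acc(\iii)=\{z(\mu)\}$ for $\mu$-almost every $\iii$.

The whole argument runs in two cases:
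\begin{itemize}
\item[(S)] a set $W\subset\Sigma_n$ is called \emph{admissible} if it is separated;
\item[(E)] $\Theta$ is exponentially separated, and every $W\subset\Sigma_n$ is called \emph{admissible}.
\end{itemize}
In either case, define
$$
\fh(z)=\lim_{\eps\downarrow0}\limsup_{n\to\infty}\tfrac1n\log\max\{\#W:W\subset\Sigma_n(z,\eps)\text{ is admissible}\}.
$$
This function is upper semicontinuous. Since singletons are admissible, the compact set $\Omega=\{\fh\ge0\}=\{\fh>-\infty\}$ consists of the limits of states of words whose lengths tend to infinity. For $z=(\mu,\xi)\in\Omega$, let
$$
\fd(z)=\fs(\fh(z),\xi).
$$
The function $\fd$ is also upper semicontinuous.

\begin{proposition}\label{prop:upper}
If $\KK\subset\Omega$ is non-empty and compact, then
$$
\dimh(\pi\{\iii:\acc(\iii)\cap\KK\ne\emptyset\})\le\max_\KK\fd,\qquad
\dimp(\pi\{\iii:\acc(\iii)\subset\KK\})\le\max_\KK\fd.
$$
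The upper Minkowski dimension of $X$ is at most $\max_\Omega\fd$.
\end{proposition}

\begin{proof}
We may assume that $\max_\KK\fd<d$. Take $\max_\KK\fd<s\le d$ and $k=\lceil s\rceil$. Then $\fh(\mu,\xi)<\la s'(s),\xi\ra$ on $\KK$. Covering $\KK$ by finitely many small balls, we find an open set $\mathcal O\supset\KK$ and $\delta>0$ such that
\begin{equation}\label{eq:sum}
\sum_{\iii\in W}\fii^s(\iii)\le e^{-\delta n}
\end{equation}
for all large $n$ and all admissible $W\subset\Sigma_n$ with states in $\mathcal O$.

Let $W$ be a maximal admissible subset of some $W'\subset\Sigma_n$. For each $\jjj\in W'$ there is $\iii\in W$ such that $f_\iii^{-1}f_\jjj$ or its inverse is within $\frac12$ of the identity. Hence $\|f_\iii^{-1}f_\jjj\|\le2$ and $f_\jjj(X)\subset f_\iii(B')$, where $B'$ is a fixed ball. The ellipsoid $f_\iii(B')$ can be covered by $C\fii^s(\iii)e^{s\kappa_k(\iii)}$ balls of radius $e^{-\kappa_k(\iii)}$. Taking $W'=\{\iii\in\Sigma_n:z(\iii)\in\mathcal O\}$ and summing \eqref{eq:sum} over large $n$, we see that the first set has zero $s$-dimensional Hausdorff measure.

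Next, let $F_m=\{\iii:z(\iii|_n)\in\mathcal O\text{ for all }n\ge m\}$. If $R$ is large, then every $\iii\in F_m$ has a prefix of length $n\ge m$ with $\kappa_k(\iii|_n)\in[R,R+\lambda_+]$. For each $n$, apply the previous paragraph to the set $W'$ of such prefixes. This covers $\pi F_m$ by $O(e^{sR})$ balls of radius $e^{-R}$. So the upper Minkowski dimension of $\pi F_m$ is at most $s$, and the second claim follows. If $\KK=\Omega$, then $F_m=\Sigma$ for large $m$, which gives the last claim.
\end{proof}

\section{Bernoulli measures}\label{sec:bern}

In this section, $\nu$ is a fully supported Bernoulli measure on $\Sigma$, with entropy $h$ and Lyapunov exponents $\chi=(\chi_1,\ldots,\chi_d)$. Let $\Gr_j$ be the Grassmannian of $j$-dimensional subspaces of $\R^d$. We write $P_V$ for the orthogonal projection onto $V$, and $\det(A|V)$ for the factor by which $A$ multiplies volume on $V$.

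We recall the standard consequences of Zariski density; see \cite[Chapters 4 and 10]{BQ} and \cite[Section 1]{Ra}. The matrices act strongly irreducibly and proximally on each exterior power, and $\chi_1<\cdots<\chi_d$. The random walk $V\mapsto A_i^\top V$ on $\Gr_j$ has a unique stationary measure $\eta_j$. For each $V\in\Gr_j$, almost surely $\frac1n\log\det(A_{\iii|_n}^\top|V)\to-(\chi_1+\cdots+\chi_j)$. The Furstenberg flag $L_1(\iii)\subset\cdots\subset L_d(\iii)$ satisfies $L_j(\iii)=A_{i_1}L_j(\sigma\iii)$, and the line $\wedge^jL_j(\iii)$ lies in any given hyperplane with probability zero.

With $H(\,\cdot\mid\cdot\,)$ denoting conditional Shannon entropy, let $I_0=0$ and
$$
I_j=h-\int H_\nu(i_1\mid P_V\pi)\dd\eta_j(V),\qquad\Delta_j=\frac{I_j-I_{j-1}}{\chi_j}.
$$
Part (1) below is the Ledrappier--Young formula of B\'ar\'any and K\"aenm\"aki \cite{BK} and Feng \cite{Feng}; see also \cite[Theorem 1.17]{Ra}. Parts (2) and (3) are due to Rapaport \cite[Theorems 1.22 and 1.20]{Ra} and go back to \cite{BHR,HR} in the plane.

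\begin{theorem}\label{thm:cited}
\textup{(1)} We have $\Delta_j\in[0,1]$. For $\eta_j$-almost every $V$, the measure $(P_V\pi)_*\nu$ is exact dimensional with dimension $\Delta_1+\cdots+\Delta_j$.

Suppose that $\dimh(\pi_*\nu)<d$, and let $m$ be the least index with $\Delta_m<1$. Say that $L_k$ \emph{factors} if, for $\eta_m$-almost every $V$, the map $P_VL_k$ agrees $\nu$-almost everywhere with a Borel function of $P_V\pi$.

\textup{(2)} If $m\ge2$, then $L_{m-1}$ factors.

\textup{(3)} If $\Theta$ is exponentially separated and $L_k$ factors for all $1\le k<m$, then $\dimh(\pi_*\nu)=\diml(\nu)$.
\end{theorem}

We call $\xi\in\R^d$ \emph{resonant} if
\begin{equation}\label{eq:res}
(\xi_{k+1}-\xi_a)\xi_b=(\xi_{k+1}-\xi_k)\xi_c
\end{equation}
for some $1\le a<k<d$ and $b,c\in\{1,\ldots,d\}$. None of these equations holds identically.

\begin{theorem}\label{thm:bern}
Let $\Theta$ be a Zariski dense and exponentially separated affine IFS on $\R^d$ without a common fixed point, and let $\nu$ be a fully supported Bernoulli measure. If $\chi(\nu)$ is not resonant, then $\dimh(\pi_*\nu)=\diml(\nu)$, and $I_j=\min\{h,\chi_1+\cdots+\chi_j\}$ for all $j$.
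\end{theorem}

The idea is to measure how accurately the point $\pi(\iii)$ determines $L_k(\iii)$. If $L_k$ factors but $L_{k-1}$ does not, then the resulting H\"older-type exponent can be computed in two ways, and comparing them gives \eqref{eq:res}.

We begin by choosing coordinates. For $K\in O(d)$ and $\iii\in\Sigma_*$, the Gram--Schmidt process gives a unique $K_\iii\in O(d)$ such that $K^\top A_\iii K_\iii$ is lower triangular with positive diagonal. Fix an ergodic stationary measure $\eta$ for the walk $K\mapsto K_i$. The span of the first $j$ columns of $K$ then has law $\eta_j$. We work on the probability space $(O(d)\times\Sigma,\eta\times\nu)$, on which $\tau(K,\iii)=(K_{i_1},\sigma\iii)$ is measure preserving and ergodic. When $n$ is understood, we abbreviate $Z\circ\tau^n$ to $Z'$. Thus $Z'$ has the same law as $Z$. We write $U_n\lessapprox e^{cn}$ if, for every $\eps>0$, the probability of $U_n>e^{(c+\eps)n}$ tends to zero.

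Let $T_n=K^\top A_{\iii|_n}K_{\iii|_n}$, and let $D_n$ be its diagonal part, with entries $t_{n,j}$. Then $\frac1n\log t_{n,j}\to-\chi_j$ almost surely. Let $x=K^\top\pi(\iii)$, let $x_{\le c}$ consist of the first $c$ coordinates of $x$, and let $\FF_c$ be the completed $\sigma$-algebra generated by $K$ and $x_{\le c}$. Almost surely there is a unique lower triangular matrix $\Lambda$ with unit diagonal whose first $j$ columns span $K^\top L_j(\iii)$ for all $j$. We have
\begin{equation}\label{eq:equiv}
x=K^\top f_{\iii|_n}(0)+T_nx',\qquad \Lambda D_n=T_n\Lambda'.
\end{equation}
By the second identity, the $j$th column of $T_n$ has norm $\lessapprox e^{-n\chi_j}$, and the inverse of the upper left $c\times c$ block of $T_n$ has norm $\lessapprox e^{n\chi_c}$.

Fix $k\in\{2,\ldots,d-1\}$, and let $w_j\in\R^{k+1}$ consist of the first $k+1$ entries of the $j$th column of $\Lambda$. For $a\le k$, let $Y_a$ be the row vector indexed by $a,\ldots,k+1$ which has last entry $1$ and annihilates $w_a,\ldots,w_k$. Each $Y_a$ is a final segment of $Y_1$, whose entries are, up to sign, Pl\"ucker coordinates of $K^\top L_k(\iii)$ divided by the leading one. In particular, $Y_k=(-y,1)$ with $y=\Lambda_{k+1,k}$. Put $\gamma_a=\chi_{k+1}-\chi_a$, and let $T_n^{(a)}$ be the square block of $T_n$ with indices $a,\ldots,k+1$. Then \eqref{eq:equiv} gives
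\begin{equation}\label{eq:Y}
Y_a'=Y_aT_n^{(a)}/t_{n,k+1},\qquad\|T_n^{(a)}\|/t_{n,k+1}\lessapprox e^{n\gamma_a}.
\end{equation}

For a random vector $Z$ and $R\ge1$, let $[Z]_R$ be the cube of the grid of mesh $e^{-R}$ containing $Z$ if $|Z|\le e^R$, and a single extra symbol otherwise. It takes $e^{O(R)}$ values. We shall often use the following form of Fano's inequality. If $\hat Z_R$ is $\mathcal G_R$-measurable and $|Z_R-\hat Z_R|\lessapprox e^{-R}$ outside an event of probability $\delta$, then
\begin{equation}\label{eq:fano}
H([Z_R]_R\mid\mathcal G_R)\le C\delta R+o(R),
\end{equation}
where $C$ depends only on the dimension of the vectors.

\begin{lemma}\label{lem:finite}
If $Z=x_{\le c}$ or $Z=(x_{\le c},Y_a)$, then $H(\iii|_n\mid K,Z)=nH(i_1\mid K,Z)$. Moreover,
\begin{align*}
H(\iii|_n\mid K,[x_{\le c}]_{n\chi_c})&\le nH(i_1\mid\FF_c)+o(n),&&1\le c\le d,\\
H(\iii|_n\mid\FF_c,[Y_a]_{n\gamma_a})&\le nH(i_1\mid\FF_c,Y_a)+o(n),&&0\le c\le d.
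\end{align*}
\end{lemma}

\begin{proof}
Given $K$ and $\iii|_t$, the vectors $Z$ and $Z\circ\tau^t$ determine each other. Since $\sigma^t\iii$ is independent of $(K,\iii|_t)$, we get $H(i_{t+1}\mid K,\iii|_t,Z)=H(i_1\mid K,Z)$. The chain rule gives the identity.

Let $\eps>0$. Approximate the conditional law of $i_1$ in $L^1$ by a uniformly continuous function and mix it with the uniform law. This gives a uniformly continuous map $Q=(Q_1,\ldots,Q_N)$ into the probability vectors, bounded away from zero, such that
\begin{equation}\label{eq:pred}
\mathbb E(-\log Q_{i_1}(K,Z))<H(i_1\mid K,Z)+\eps.
\end{equation}
Let $\eps n\le t\le(1-\eps)n$. By \eqref{eq:equiv} and \eqref{eq:Y}, the conditioning data in either inequality, together with $\iii|_t$, give an estimate $\hat Z$ of $Z\circ\tau^t$ whose error tends to zero in probability, uniformly in $t$. By Gibbs' inequality, the entropy of $i_{t+1}$ given these data is at most $\mathbb E(-\log Q_{i_{t+1}}(K_{\iii|_t},\hat Z))$. This is less than $H(i_1\mid K,Z)+2\eps$ for large $n$. Summing over $t$ finishes the proof.
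\end{proof}

We say that $Y_a$ is \emph{$\beta$-regular} if $H([Y_a]_{\beta R}\mid K,[\pi(\iii)]_R)=o(R)$ as $R\to\infty$.

\begin{lemma}\label{lem:descend}
If $Y_a$ is $\beta$-regular and $\beta>\gamma_a/\chi_c$, then $Y_a$ is $\FF_{c-1}$-measurable.
\end{lemma}

\begin{proof}
Choose $1/\chi_c<t<\beta/\gamma_a$, and put $n=\lfloor tR\rfloor$ and $\theta=\beta-t\gamma_a>0$. By \eqref{eq:equiv}, the data $K$, $\iii|_n$, and $x'_{\le c-1}$ determine $\pi(\iii)$ with error $\lessapprox e^{-R}$. By \eqref{eq:Y}, the data $K$, $\iii|_n$, and $[Y_a]_{\beta R}$ determine $Y_a'$ with error $\lessapprox e^{-\theta R}$. Hence regularity and \eqref{eq:fano} give
$$
H([Y_a]_{\theta R}\mid\FF_{c-1})=H([Y_a']_{\theta R}\mid K,\iii|_n,x'_{\le c-1})=o(R).
$$
This holds along all real $R\to\infty$. Therefore, by Lemma~\ref{lem:finite},
\begin{align*}
nH(i_1\mid\FF_{c-1})&\le H(\iii|_n\mid\FF_{c-1},[Y_a]_{n\gamma_a})+H([Y_a]_{n\gamma_a}\mid\FF_{c-1})\\
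&\le nH(i_1\mid\FF_{c-1},Y_a)+o(n).
\end{align*}
So $H(i_1\mid\FF_{c-1})=H(i_1\mid\FF_{c-1},Y_a)$, and the same is then true of every $\iii|_n$. Thus $\iii$ and $Y_a$ are conditionally independent given $\FF_{c-1}$. Since $Y_a$ is a function of $(K,\iii)$, it is $\FF_{c-1}$-measurable.
\end{proof}

\begin{lemma}\label{lem:rotate}
If $Y_k$ is $\beta$-regular, then so is $Y_a$ for every $a\le k$.
\end{lemma}

\begin{proof}
For a matrix $g$ with columns $g_j$, let $u(g)=g_1\wedge\cdots\wedge g_k$ and $v(g)=g_1\wedge\cdots\wedge g_{k-1}\wedge g_{k+1}$. If $\ell$ is a unit vector in $\wedge^kL_k(\iii)$, then $y=\la v(K),\ell\ra/\la u(K),\ell\ra$. We claim that, for almost every $\iii$, no proper subspace of $\ell^\perp$ contains $v(K)-yu(K)$ for $\eta$-almost every $K$.

Otherwise there is $\ell_*\notin\R\ell$ such that the polynomial
$$
F(g)=\la u(g),\ell\ra\la v(g),\ell_*\ra-\la v(g),\ell\ra\la u(g),\ell_*\ra
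$$
vanishes on the support of $\eta$. This support is invariant under $K\mapsto K_\jjj$, and the zero set of $F$ is invariant under right multiplication by upper triangular matrices. Hence $F(A_\jjj^\top K)=0$ for all $\jjj$ and all $K$ in the support. By Zariski density, $F=0$. Now write $\ell=e_1\wedge\cdots\wedge e_k$ with orthonormal $e_j$, and consider $u=(e_1+b_1)\wedge\cdots\wedge(e_k+b_k)$ with $b_j\in L_k(\iii)^\perp$. We have $\la u,\ell\ra=1$. As $F=0$, replacing one $b_j$ by zero does not change $\la u,\ell_*\ra$. So $\la u,\ell_*\ra$ is constant. These $u$ span $\wedge^k\R^d$, and hence $\ell_*\in\R\ell$. This proves the claim.

Let $K^1,\ldots,K^r$ be copies of $K$, independent of each other and of $(K,\iii)$, and put $y^l=y(K^l,\iii)$. By the claim, the vectors $v(K^l)-y^lu(K^l)$ span $\ell^\perp$ outside an event of probability $\delta_r$, where $\delta_r\to0$. When they do, the $K^l$ and $[y^l]_{\beta R}$ determine the line $\R\ell$, and hence $Y_a$ if $K$ is also known, with error at most $e^{-\beta R}$ times a finite random constant. By the assumption and \eqref{eq:fano},
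$$
H([Y_a]_{\beta R}\mid K,K^1,\ldots,K^r,[\pi(\iii)]_R)\le C\delta_r\beta R+o(R).
$$
By independence, the $K^l$ can be removed from the conditioning. Let $r\to\infty$.
\end{proof}

The \emph{hull} of a random vector with respect to a $\sigma$-algebra is the linear span of the support of its conditional law. It is the smallest measurable subspace which contains the vector almost surely, so it can only grow when the $\sigma$-algebra is made smaller.

\begin{lemma}\label{lem:gain}
Let $c\ge1$. If $Y_a$ is $\FF_c$-measurable and $w_k$ almost surely belongs to the $\FF_c$-hull of $w_a$, then $Y_k$ is $(\gamma_a/\chi_c)$-regular.
\end{lemma}

\begin{proof}
Let $\iii^1,\ldots,\iii^r$ be conditionally independent copies of $\iii$ given $\FF_c$. They share $K$, $x_{\le c}$, and $Y_a$, and hence also $w_k=(0,\ldots,0,1,y)$. Write $J=(\iii^1|_n,\ldots,\iii^r|_n)$, $\zeta=[x_{\le c}]_{n\chi_c}$, and $\upsilon=[Y_k]_{n\gamma_a}$. Both $\zeta$ and $\upsilon$ are $\FF_c$-measurable. By Lemma~\ref{lem:finite} and conditional independence,
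$$
H(J\mid K,\zeta)\le rH(\iii|_n\mid\FF_c)+o(n)=H(J\mid\FF_c)+o(n)\le H(J\mid K,\zeta,\upsilon)+o(n).
$$
By the symmetry of mutual information, it follows that
\begin{equation}\label{eq:copies}
H(\upsilon\mid K,\zeta)\le H(\upsilon\mid K,J)+o(n).
\end{equation}

We estimate $Y_k$ from $K$ and $J$. Among the row vectors with last entry $1$, choose $\hat Y$ to minimize the maximum of $|\hat YT_n^{(a)}|/t_{n,k+1}$ over the $r$ copies. By \eqref{eq:Y}, this maximum is $\lessapprox1$ for $Y_a$, and hence also for $\hat Y$. By \eqref{eq:equiv}, each copy satisfies $w_a=T_n^{(a)}w_a'/t_{n,a}$, where the first $a-1$ coordinates are zero and omitted. Thus, for each copy,
$$
|(Y_a-\hat Y)w_a|\lessapprox e^{-n\gamma_a}.
$$
Outside an event of probability $\delta_r\to0$, the $r$ copies of $w_a$ span the hull. Then $w_k$ is a linear combination of them with coefficients which do not depend on $n$, and so $|(Y_a-\hat Y)w_k|\lessapprox e^{-n\gamma_a}$. The last entry of $Y_a-\hat Y$ is zero, so the left-hand side is exactly the error in the entry $-y$. By \eqref{eq:fano} and \eqref{eq:copies}, $H(\upsilon\mid K,\zeta)\le C\delta_r\gamma_an+o(n)$. Let $r\to\infty$ and note that $H(\zeta\mid K,[\pi(\iii)]_{n\chi_c})=O(1)$.
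\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bern}]
If $\dimh(\pi_*\nu)=d$, then $I_j=\chi_1+\cdots+\chi_j\le h$ for all $j$, and we are done. Otherwise let $m$ be as in Theorem~\ref{thm:cited}. We show that $L_1,\ldots,L_{m-1}$ factor. If not, then by Theorem~\ref{thm:cited}(2) there is $2\le k\le m-1$ such that $L_k$ factors and $L_{k-1}$ does not. In particular, every $Y_a$ is $\FF_m$-measurable.

Let $S_a\subset\R^{k+1}$ be the $\FF_m$-hull of $w_a$, and let matrices act on $\R^{k+1}$ through their upper left blocks. The hull of $w_a$ with respect to $\FF_m$ and $\iii|_n$ together is $T_nS_a'$, so $T_nS_a'\subset S_a$. The dimensions of the two spaces have the same law, and hence $T_nS_a'=S_a$. By \eqref{eq:equiv},
$$
\Lambda^{-1}S_a=D_n(\Lambda^{-1}S_a)'.
$$
Consider the reduced echelon basis of $\Lambda^{-1}S_a$. Its set of pivots $J_a$ is invariant, and so almost surely constant. Every non-pivot entry $e$ satisfies $e=(t_{n,i}/t_{n,j})e'$ for some $i\ne j$. The ratio tends to $0$ or $\infty$ while $e'$ has the law of $e$, so $e=0$. Thus $S_a$ is spanned by the $w_j$ with $j\in J_a$. Since $L_k$ factors, $J_a\subset\{1,\ldots,k\}$.

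If $k\notin J_a$ for all $a<k$, then the span of $w_1,\ldots,w_{k-1}$ equals $S_1+\cdots+S_{k-1}$ and is $\FF_m$-measurable. The projection $\R^m\to\R^{k+1}$ is injective on the image of $K^\top L_k$ in $\R^m$, and this image is $\FF_m$-measurable. So $L_{k-1}$ would factor. Hence there is $a<k$ with $w_k\in S_a$ almost surely.

Let $b$ and $c$ be the least indices for which $Y_k$ is $\FF_b$-measurable and $Y_a$ is $\FF_c$-measurable. Then $b\le c\le m$. Also $b\ge1$, since for fixed $K$ each value of $y$ confines $\wedge^kL_k(\iii)$ to a hyperplane. The $\FF_c$-hull of $w_a$ contains $S_a$, so $Y_k$ is $(\gamma_a/\chi_c)$-regular by Lemma~\ref{lem:gain}. Lemma~\ref{lem:descend} and the minimality of $b$ give
$$
\gamma_a/\chi_c\le\gamma_k/\chi_b.
$$
On the other hand, Lemma~\ref{lem:gain} with $(k,b)$ in place of $(a,c)$ shows that $Y_k$ is $(\gamma_k/\chi_b)$-regular. By Lemma~\ref{lem:rotate}, so is $Y_a$. Lemma~\ref{lem:descend} and the minimality of $c$ give
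$$
\gamma_k/\chi_b\le\gamma_a/\chi_c.
$$
Thus $\chi$ is resonant, a contradiction.

Theorem~\ref{thm:cited}(3) now gives $\sum_j\Delta_j=s$, where $s=\diml(\nu)<d$. We also have $\sum_j\Delta_j\chi_j=I_d\le h=\la s'(s),\chi\ra$. Since $\Delta_j\in[0,1]$ and the exponents are strictly increasing, this forces $(\Delta_1,\ldots,\Delta_d)=s'(s)$. The formula for $I_j$ follows.
\end{proof}

\section{Dominated subsystems}\label{sec:subsys}

Dominated subsystems are used in \cite{BJKR,MSe,MSh}, and strongly separated ones are extracted from overlapping systems in \cite{BKK}. Our subsystems will instead be separated in the space of pointed flags, so their cylinders in $\R^d$ are allowed to cross. The first lemma is a version of a theorem of Abels, Margulis, and Soifer \cite{AMS}. A matrix is \emph{loxodromic} if its eigenvalues have $d$ distinct moduli.

\begin{lemma}\label{lem:cone}
There are a semigroup $\Gamma\subset\Sigma_*$, a finite set $F\subset\Sigma_*$, a compact set $\CC$ of complete flags with non-empty interior, and a flag $U$ with the following properties.
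\begin{enumerate}
\item For each $\iii\in\Sigma_*$ there are $\jjj_1,\jjj_2\in F$ with $\jjj_1\iii\jjj_2\in\Gamma$.
\item If $\iii\in\Gamma$, then $A_\iii$ is loxodromic, $A_\iii\CC\subset\CC$, and $A_\iii^l\CC$ shrinks to the attracting flag of $A_\iii$ as $l\to\infty$.
\item Both $\det(A_\iii|L_j)$ and $\det(A_\iii^\top|U_j)$ are comparable to $\|\wedge^jA_\iii\|$, uniformly in $\iii\in\Gamma$, $L\in\CC$, and $j$.
\item $\Gamma$ is Zariski dense and has no common fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
A Zariski dense semigroup contains a loxodromic element $g=A_\kkk$; see \cite[Chapter 6]{BQ}. In this proof, we use an auxiliary inner product in which its eigenvectors $e_1,\ldots,e_d$, ordered by decreasing modulus, are orthonormal. Let $\Pi_j$ be the orthogonal projection of $\wedge^j\R^d$ onto $e^j=e_1\wedge\cdots\wedge e_j$, and let $C_j(t)=\{\ell:|\ell-\Pi_j\ell|\le t|\Pi_j\ell|\}$. Define
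$$
\Gamma=\{\iii:(\wedge^jA_\iii)C_j(1)\subset C_j(\tfrac12)\text{ for all }j\},\qquad
\CC=\{L:\wedge^jL_j\subset C_j(\tfrac12)\text{ for all }j\}.
$$
Then (2) follows from the contraction of the Hilbert metric. If $\iii\in\Gamma$ and $T=\wedge^jA_\iii$, then the functional $\ell\mapsto\la e^j,T\ell\ra$ has no zeros on $C_j(1)\setminus\{0\}$, and its modulus there is comparable to $|T\ell|$. Hence $|\la e^j,T\ell\ra|$ is comparable to $\|T\||\ell|$ on $C_j(\frac12)$. This gives (3), with $U_j$ the Euclidean orthogonal complement of $e_{j+1},\ldots,e_d$.

Let $T_j$ be operators of norm one on $\wedge^j\R^d$, $1\le j<d$. By Zariski density, there are words $\jjj,\jjj_*$ such that $\la e^j,(\wedge^jA_\jjj)T_j(\wedge^jA_{\jjj_*})e^j\ra\ne0$ for all $j$. By compactness, finitely many pairs suffice for all such tuples, with these numbers bounded away from zero. Take $T_j=\wedge^jA_\iii/\|\wedge^jA_\iii\|$. As $l\to\infty$, a scalar multiple of $\wedge^j(g^lA_{\jjj\iii\jjj_*}g^l)$ tends to $\Pi_j$, uniformly in $\iii$. A single large $l$ therefore gives (1).

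By (1), finitely many translates of the Zariski closure of $\Gamma$ cover $GL_d(\R)$, so $\Gamma$ is Zariski dense. If $\Gamma$ fixed a point $x$, then (1), applied to long words, would give $X\subset\{f_\jjj^{-1}(x):\jjj\in F\}$. But a finite set which an injective contraction maps into itself is a singleton.
\end{proof}

By (2) and (3), $\kappa(\iii\jjj)=\kappa(\iii)+\kappa(\jjj)+O(1)$ on $\Gamma$. Hence, if $\iii=\iii_1\cdots\iii_l$ with $\iii_t\in\Gamma$, then
\begin{equation}\label{eq:add}
z(\iii)=\sum_{t=1}^l\frac{|\iii_t|}{|\iii|}z(\iii_t)+O\Bigl(\frac l{|\iii|}\Bigr).
\end{equation}
For a probability vector $p$ on $\Gamma\cap\Sigma_n$, the law of large numbers then gives
\begin{equation}\label{eq:mean}
z(\mu_p)=\sum_\iii p(\iii)z(\iii)+O(1/n).
\end{equation}
Applying this to the product weights on $\Gamma\cap\Sigma_{ln}$ and letting $l\to\infty$, we see that $p\mapsto z(\mu_p)$ is continuous on the closed simplex.

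Fix a closed ball $B$ with $f_i(B)\subset B$ for all $i$. Let $\BB=B\times\CC$ and $\hat f_\iii(x,L)=(f_\iii(x),A_\iii L)$, so that $\hat f_\iii(\BB)\subset\BB$ for $\iii\in\Gamma$. We call $W\subset\Gamma\cap\Sigma_n$ \emph{disjoint} if the sets $\hat f_\iii(\BB)$, $\iii\in W$, are pairwise disjoint. Concatenations of disjoint sets are disjoint.

\begin{lemma}\label{lem:sep}
\textup{(1)} Let $0<\delta\le1\le T$, let $W$ be $\delta$-separated, and let $\iii\in W$. Then at most $(3T^2/\delta)^{(d+1)^2}$ words $\jjj\in W$ satisfy $\|f_\iii^{-1}f_\jjj\|\le T$ and $\|f_\jjj^{-1}f_\iii\|\le T$.

\textup{(2)} If $\iii,\jjj\in\Gamma$ and $\hat f_\iii(\BB)\cap\hat f_\jjj(\BB)\ne\emptyset$, then $\|f_\iii^{-1}f_\jjj\|\le C\exp\max_j|\kappa_j(\iii)-\kappa_j(\jjj)|$.

\textup{(3)} A disjoint set $W$ is exponentially separated, and it has a separated subset with at least $\#W/C$ elements.

The constant $C$ does not depend on the words or on $W$.
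\end{lemma}

\begin{proof}
(1) The matrices $f_\iii^{-1}f_\jjj$ lie in a ball of radius $T$ and are at least $\delta/T$ apart. Compare volumes.

(2) There are $L,L^*\in\CC$ with $A_\iii L=A_\jjj L^*$. In orthonormal bases adapted to these three flags, $A_\iii=DT$ and $A_\jjj=D_*T_*$, where $D,D_*$ are diagonal and $T,T_*$ are upper triangular with unit diagonal. By Lemma~\ref{lem:cone}(3), $|D_{jj}|$ is comparable to $e^{-\kappa_j(\iii)}$. For $l>j$, the number $D_{11}\cdots D_{jj}T_{jl}$ is a $j\times j$ minor of $A_\iii$. So $T$ is bounded, and hence so is $T^{-1}$. The same holds for $\jjj$. This bounds $A_\iii^{-1}A_\jjj=T^{-1}D^{-1}D_*T_*$. The bound for the translation part follows, because $f_\iii^{-1}f_\jjj$ maps some point of $B$ into $B$.

(3) Fix an interior point $\omega$ of $\BB$. The sets $\hat f_\iii(\BB)$, $\iii\in W$, are a positive distance apart, and the maps $\hat f_\iii$ are bi-Lipschitz. Hence, for distinct $\iii,\jjj\in W^l$, the distance between $\hat f_\iii(\omega)$ and $\hat f_\jjj(\omega)$ is at least $c^l$, where $c=c(W)>0$. This distance is $O(\|A_\iii^{-1}\|\|f_\iii-f_\jjj\|)$, so $W$ is exponentially separated. Next, choose $\delta>0$ so that every affine map within $\delta$ of the identity sends $\omega$ into $\BB$. Then $W$ is $\delta$-separated. By (1) with $T=2$, each word of $W$ violates $\frac12$-separation with boundedly many others, and we can choose the subset greedily.
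\end{proof}

\begin{lemma}\label{lem:family}
Let $z\in\Omega$ and $\eps>0$. There are arbitrarily large $n$ and sets $W,W_0\subset\Gamma\cap\Sigma_n$ such that $W\subset\Sigma_n(z,\eps)$, $\#W\ge e^{n(\fh(z)-\eps)}$, and $W_0$ is Zariski dense without a common fixed point. In case \textup{(S)}, $W\cup W_0$ is disjoint.
\end{lemma}

\begin{proof}
For $\kkk\in\Gamma$, the matrix $A_\kkk^2$ is diagonalizable with positive eigenvalues. So the Zariski closure of the group generated by $A_\kkk^{2l}$ is a Zariski connected group $G(\kkk)$ which does not depend on $l\ge1$. Choose $\kkk_1,\kkk_2,\ldots\in\Gamma$ so that $A_{\kkk_t}$ fixes none of the earlier attracting flags, and $A_{\kkk_t}^2$ lies outside the algebraic group generated by $G(\kkk_1),\ldots,G(\kkk_{t-1})$. As long as this group is proper, these are non-empty Zariski open conditions. The group is connected, so its dimension increases at each step until it is $GL_d(\R)$.

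If the chosen maps all have the same fixed point, add a word of $\Gamma$ with a different one. This gives $\kkk_1,\ldots,\kkk_r$. Finally, choose $\kkk_0\in\Gamma$ with a new attracting flag. The maps $\hat f_{\kkk_t}$ have distinct attracting points in $\BB$. After replacing the words by high even powers, we may therefore assume that $\{\kkk_0,\ldots,\kkk_r\}$ is a disjoint subset of some $\Sigma_{n_0}$.

Let $\delta>0$ be small. For arbitrarily large $m$, there is an admissible set $W_1\subset\Sigma_m(z,\delta)$ with $\#W_1\ge e^{m(\fh(z)-\delta)}$. At the cost of a constant factor, we may assume that one pair $\jjj_1,\jjj_2\in F$ gives $\jjj_1\iii\jjj_2\in\Gamma$ for all $\iii\in W_1$. In case (S), parts (2) and (1) of Lemma~\ref{lem:sep} show that each set $\hat f_{\jjj_1\iii\jjj_2}(\BB)$ meets $O(e^{4(d+1)^2\delta m})$ of the others. Losing this factor, we may assume that the sets are pairwise disjoint.

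Let $W_2=\{\kkk_0\jjj_1\iii\jjj_2:\iii\in W_1\}$, and let $m_*=m+O(1)$ be the length of its words. Put $n=m_*n_0$, $W=W_2^{n_0}$, and $W_0=\{\kkk_1^{m_*},\ldots,\kkk_r^{m_*}\}$. By \eqref{eq:add}, these sets have the required properties if $\delta$ is small and $m$ is large.
\end{proof}

\begin{proposition}\label{prop:concave}
The set $\Omega$ is convex and $\fh$ is concave on $\Omega$.
\end{proposition}

\begin{proof}
Let $W\subset\Sigma_n$ and $W_*\subset\Sigma_m$ be given by Lemma~\ref{lem:family} for $z$ and $z_*$, with $n$ and $m$ large. By \eqref{eq:add}, the set $W^mW_*^n\subset\Sigma_{2mn}$ has states within $2\eps$ of $(z+z_*)/2$. It has at least $e^{mn(\fh(z)+\fh(z_*)-2\eps)}$ elements. By Lemma~\ref{lem:sep}(3), a fixed proportion of them form an admissible set. Thus $\fh$ is midpoint concave, and concavity follows from upper semicontinuity.
\end{proof}

\begin{proposition}\label{prop:approx}
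Let $z\in\Omega$ and $\eps>0$. There is a probability vector $p$ on some $\Gamma\cap\Sigma_n$ such that $\|z(\mu_p)-z\|<\eps$, $h(\mu_p)>\fh(z)-\eps$, and Theorem~\ref{thm:bern} applies to the support of $p$ and the measure $\nu_p$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:family} with $\eps/2$ and a large length, and let $W_1=W\cup W_0$. In both cases (S) and (E), $W_1$ is exponentially separated, Zariski dense, and has no common fixed point. The same is then true of every $W_1^l$. By \eqref{eq:mean}, the uniform weights on $W^l$ satisfy the two inequalities. By continuity, it suffices to find $l$ such that $\chi(\mu_p)$ is non-resonant for a dense set of positive probability vectors $p$ on $W_1^l$.

For a word $\iii$ over $W_1$, let $\lambda(\iii)=\lim_t\kappa(\iii^t)/t=\kappa(\iii)+O(1)$. By a theorem of Benoist \cite[Theorem 7.4]{BQ}, in a Zariski dense semigroup of loxodromic matrices the vectors $\lambda(\iii\jjj)-\lambda(\iii)-\lambda(\jjj)$ span the hyperplane $\{\xi:\sum_j\xi_j=0\}$. Since $\lambda(\iii)$ has positive entries, there are words $\iii_1,\ldots,\iii_d$ over $W_1$ for which the $\lambda(\iii_r)$ form a basis of $\R^d$.

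The resonant vectors are the zeros of a non-zero homogeneous polynomial $Q$. Choose positive integers $t_r$ with $Q(\sum_rt_r\lambda(\iii_r))\ne0$. The word $\iii=\iii_1^{tt_1}\cdots\iii_d^{tt_d}$ has $\lambda(\iii)=t\sum_rt_r\lambda(\iii_r)+O(1)$, so $Q(\lambda(\iii))\ne0$ for large $t$. Let $l$ be such that $\iii\in W_1^l$. The function $p\mapsto Q(\chi(\mu_p))$ is continuous on the simplex over $W_1^l$, and it is non-zero at the vertex $\iii$. It is also real analytic in the interior. Indeed, by Peres \cite{Peres}, a simple top Lyapunov exponent depends analytically on positive weights, and this applies to each exterior power. So the function is non-zero on a dense set.
\end{proof}

\section{Lower bound}\label{sec:lower}

A ball in $\R^d$ depends on the symbols of a word at $d$ different time scales. To concatenate subsystems, we therefore need more than their dimensions. We use the following estimate, which is uniform in the direction of projection and does not depend on what comes after the word. For $z=(\mu,\xi)\in\Omega$, write
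$$
J_j(z)=\min\{\fh(z),\xi_1+\cdots+\xi_j\}.
$$

\begin{proposition}\label{prop:block}
Let $z\in\Omega$ and $\eps>0$. For all large multiples $L$ of some integer, there is a probability vector $p$ on $\Gamma\cap\Sigma_L$, whose support is Zariski dense and has no common fixed point, with the following property. For every complete flag $V$ there is $W(V)\subset\Gamma\cap\Sigma_L(z,\eps)$ such that $p(W(V))\ge1-\eps$ and
\begin{equation}\label{eq:block}
p\bigl(\{\iii\in W(V):\dist(P_{V_j}y,P_{V_j}f_\iii(X))\le e^{-2\lambda_+L}\}\bigr)\le e^{-L(J_j(z)-\eps)}
\end{equation}
for all $y\in\R^d$ and $j\in\{1,\ldots,d\}$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:approx} with a small $\delta$ in place of $\eps$. Regard the support $W\subset\Sigma_n$ as the alphabet, and let $\nu$, $h$, $\eta_j$, and $I_j$ be as in Section~\ref{sec:bern} for this system. By Theorem~\ref{thm:bern}, $I_j\ge n(J_j(z)-d\delta)$. We take $L=ln$ and $p(\iii)=\nu([\iii])$ for $\iii\in W^l$.

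As in \eqref{eq:pred}, for each $j$ there is a uniformly continuous map $Q^j$ from $\Gr_j\times\R^d$ into the probability vectors on $W$, bounded away from zero, such that
$$
g_j(E,\jjj)=-\log Q^j_{j_1}(E,P_E\pi(\jjj))
$$
has integral less than $h-I_j+\delta$ with respect to $\eta_j\times\nu$. Here $j_1$ is the first letter of $\jjj\in W^\N$. The averages
\begin{equation}\label{eq:avg}
\frac1l\sum_{t=0}^{l-1}g_j(A_{\jjj|_t}^\top V_j,\sigma^t\jjj)
\end{equation}
converge in probability to this integral, uniformly in $V$. This is Breiman's argument \cite{Breiman}. By approximation, we may assume that $g_j$ depends only on the subspace and finitely many letters. These form a Feller chain on a compact space, with a unique stationary measure and a transition operator $\mathsf P$. So $g_j-\int g_j$ is a uniform limit of functions $u-\mathsf Pu$. The sums of such a function along the chain are, up to a bounded term, martingales with bounded increments.

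Let $W(V)$ consist of the $\iii\in W^l\cap\Sigma_L(z,\eps)$ for which $p(\iii)\le e^{-l(h-\delta)}$ and, for some $\jjj\in[\iii]$ and all $j$, the average \eqref{eq:avg} is less than $h-I_j+2\delta$. Then $p(W(V))\to1$ as $l\to\infty$, uniformly in $V$.

Fix $j$ and $y$. For $\iii\in W^l$, write $E_t=A_{\iii|_t}^\top V_j$ and
$$
q(\iii)=\prod_{t=0}^{l-1}Q^j_{i_{t+1}}\bigl(E_t,P_{E_t}f_{\iii|_t}^{-1}(y)\bigr).
$$
Summing over the letters from the last to the first gives $\sum_{\iii\in W^l}q(\iii)=1$. Suppose that $\iii$ belongs to the set in \eqref{eq:block}, and let $\jjj\in[\iii]$ be as above. We have $|P_{A^\top E}A^{-1}v|\le\|A^{-1}\||P_Ev|$ for every invertible $A$, subspace $E$, and vector $v$. Hence
$$
|P_{E_t}f_{\iii|_t}^{-1}(y)-P_{E_t}\pi(\sigma^t\jjj)|\le e^{-\lambda_+L}+e^{-\lambda_-n(l-t)}\diam(X).
$$
By the uniform continuity of $\log Q^j$, it follows that $q(\iii)\ge e^{-l(h-I_j+3\delta)}$ if $l$ is large. So there are at most $e^{l(h-I_j+3\delta)}$ such words, and their total mass is at most $e^{-l(I_j-4\delta)}$. This gives \eqref{eq:block} when $(d+4)\delta\le\eps$.
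\end{proof}

We now determine the dimension of $G(\KK)=\{\iii\in\Sigma:\acc(\iii)=\KK\}$. Concatenating longer and longer blocks is a standard method for entropy and for conformal systems; see \cite{BOS,FFW,Olsen,PS}. Here it is \eqref{eq:block} that controls the measure of balls.

\begin{theorem}\label{thm:sat}
If $\KK\subset\Omega$ is non-empty, compact, and connected, then $G(\KK)\ne\emptyset$ and
$$
\dimh(\pi G(\KK))=\inf_\KK\fd,\qquad\dimp(\pi G(\KK))=\max_\KK\fd.
$$
\end{theorem}

\begin{proof}
The upper bounds follow from Proposition~\ref{prop:upper}, applied to the points of $\KK$ and to $\KK$ itself.

Since $\KK$ is compact and connected, there are $z_k\in\KK$ whose set of accumulation points is $\KK$ and for which $\|z_{k+1}-z_k\|\to0$. We let this sequence pause for longer and longer times at a point where $\fd$ is maximal. Then we can also choose $0\le s_k\le\fd(z_k)$ with $s_{k+1}-s_k\to0$, $\liminf s_k=\inf_\KK\fd$, and $\limsup s_k=\max_\KK\fd$.

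Let $L_k\ge k$, $p_k$, and $W_k(\cdot)$ be given by Proposition~\ref{prop:block} for $z_k$ and $\eps_k=1/(k+1)$. Choose $0=N_0<N_1<\cdots$ so that $L_k$ divides $N_k-N_{k-1}$ and $N_k\ge k(N_{k-1}+L_{k+1})$. Put $k(t)=k$ for $N_{k-1}<t\le N_k$. Then $L_{k(t)}=o(t)$. For fixed $c>1$ and large $R$, the interval $[R/c,cR]$ contains at most one $N_k$. Hence
\begin{equation}\label{eq:slow}
\sup_{R/c\le t\le cR}\bigl(\|z_{k(t)}-z_{k(R)}\|+|s_{k(t)}-s_{k(R)}|\bigr)\to0\qquad\text{as }R\to\infty.
\end{equation}

We build a random infinite word block by block. If the word $\jjj$ chosen so far satisfies $N_{k-1}\le|\jjj|<N_k$, then we draw the next block from $p_k$ conditioned on $W_k(A_\jjj^\top U)$, where $U$ is the flag of Lemma~\ref{lem:cone}. Let $\theta$ be the law of the resulting word. By \eqref{eq:add} and \eqref{eq:slow}, $\|z(\iii|_t)-z_{k(t)}\|\to0$ uniformly on the support of $\theta$. In particular, this support is contained in $G(\KK)$.

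Fix $\delta\in(0,1)$, and let $y\in\R^d$ and $R$ be large. Write $z_{k(R)}=(\mu,\xi)$ and $s=s_{k(R)}$, and put $R_j=(1-\delta)R/\xi_j$ and $R_{d+1}=0$. Consider a block $\iii$ which ends at a time $t\in(R_{j+1},R_j]$. Let $k=k(t)$, let $\jjj$ be the word preceding the block, and let $V=A_\jjj^\top U$. Since $\kappa_j$ increases along a word, $\kappa_j(\jjj)\le(1-\delta)R+o(R)$. By Lemma~\ref{lem:cone}(3), the least singular value of $A_\jjj^\top|U_j$ is at least
$$
\det(A_\jjj^\top|U_j)/\|\wedge^{j-1}A_\jjj\|\ge C^{-1}e^{-\kappa_j(\jjj)}.
$$
Therefore $|P_{V_j}v|\le Ce^{\kappa_j(\jjj)}|A_\jjj v|$ for all $v\in\R^d$. If $f_{\jjj\iii}(X)$ meets $B(y,e^{-R})$, then
$$
\dist\bigl(P_{V_j}f_\jjj^{-1}(y),P_{V_j}f_\iii(X)\bigr)\le e^{-\delta R+o(R)}\le e^{-2\lambda_+L_k},
$$
because $L_k=o(R)$. By \eqref{eq:block}, the probability of this, conditional on $\jjj$, is at most $2e^{-L_k(J_j(z_k)-\eps_k)}$.

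We multiply these bounds over the $o(R)$ blocks which end by the time $R_1$. Since $s_k\le\fd(z_k)$, the number $J_j(z_k)$ is at least the value at $(z_k,s_k)$ of the continuous function $((\mu,\xi),s)\mapsto\sum_{i\le j}s'(s)_i\xi_i$. Using \eqref{eq:slow}, we obtain
\begin{align*}
-\log\pi_*\theta(B(y,e^{-R}))&\ge\sum_{j=1}^d(R_j-R_{j+1})\sum_{i=1}^js'(s)_i\xi_i-o(R)\\
&=\sum_{i=1}^ds'(s)_i\xi_iR_i-o(R)=(1-\delta)s_{k(R)}R-o(R),
\end{align*}
uniformly in $y$. As $\delta$ is arbitrary, the lower and upper local dimensions of $\pi_*\theta$ are everywhere at least $\liminf s_k$ and $\limsup s_k$, respectively. This proves both lower bounds.
\end{proof}

\section{Birkhoff averages and Lyapunov exponents}\label{sec:spectra}

Let $\Psi$ be one of the continuous affine maps $(\mu,\xi)\mapsto\int\Phi\dd\mu$ and $(\mu,\xi)\mapsto\xi$ on $\ZZ$, and put $\KK_\alpha=\Omega\cap\Psi^{-1}(\alpha)$. The corresponding level set is $E(\alpha)=\{\iii:\acc(\iii)\subset\KK_\alpha\}$. It contains $G(\{z\})$ for each $z\in\KK_\alpha$. By Proposition~\ref{prop:upper} and Theorem~\ref{thm:sat}, it is non-empty exactly when $\alpha$ belongs to the compact convex set $\Psi(\Omega)$, and then
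\begin{equation}\label{eq:level}
\dimh(\pi E(\alpha))=\dimp(\pi E(\alpha))=\max_{\KK_\alpha}\fd.
\end{equation}
It remains to identify this maximum. To match $\alpha$ exactly, we use a topological argument, as in \cite[Section 4]{BJKR}.

\begin{proposition}\label{prop:exact}
If $\alpha$ is in the relative interior of $\Psi(\Omega)$, then
$$
\max_{\KK_\alpha}\fd=\sup\{\dimh(\pi_*\mu):\mu\in\EE_\sigma(\Sigma),\ \Psi(z(\mu))=\alpha\}.
$$
\end{proposition}

\begin{proof}
Each such $\mu$ is carried by $E(\alpha)$, which gives one inequality. For the other, let $z=(\mu,\xi)$ maximize $\fd$ on $\KK_\alpha$. Choose $z_0^*,\ldots,z_l^*\in\Omega$, where $l=\dim\Psi(\Omega)$, whose images under $\Psi$ span an $l$-simplex with $\alpha$ in its relative interior. For small $\delta>0$, the points $z_r=(1-\delta)z+\delta z_r^*$ have the same property, and $\fh(z_r)\ge(1-\delta)\fh(z)$ by concavity.

Let $p_r$ and $W_r(\cdot)$ be given by Proposition~\ref{prop:block} for $z_r$ and $\eps$, with a common length $L\ge1/\eps$. For a probability vector $t=(t_0,\ldots,t_l)$, put $p(t)=\sum_rt_rp_r$. By \eqref{eq:mean}, $z(\mu_{p(t)})$ is continuous in $t$ and within $O(\eps)$ of $\sum_rt_rz_r$. If $\eps$ is small, then Brouwer's fixed point theorem gives $t$ such that $p=p(t)$ satisfies $\Psi(z(\mu_p))=\alpha$.

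We estimate the numbers $I_j$ for the Bernoulli measure $\nu_p$. Fix a flag $V$ and let $J=\min_rJ_j(z_r)-\eps$. For $y\in V_j$, define
$$
Q_\iii(y)=\frac12\sum_{r=0}^lt_rp_r(\iii)\bigl(1+e^{LJ}\mathbf 1\{\iii\in W_r(V),\ y\in P_{V_j}f_\iii(X)\}\bigr).
$$
By \eqref{eq:block}, $\sum_\iii Q_\iii(y)\le1$. By Gibbs' inequality, the mutual information of the first block $\iii$ and the point $y=P_{V_j}\pi$ is therefore at least $\mathbb E\log(Q_\iii(y)/p(\iii))$. By the concavity of the logarithm, this is at least
$$
\sum_rt_r\sum_\iii p_r(\iii)\log\frac{1+e^{LJ}\mathbf 1\{\iii\in W_r(V)\}}2\ge(1-\eps)L\max\{J,0\}-\log2.
$$
Hence $I_j/L\ge J_j(z)-O(\delta+\eps)$. Write $\chi=\chi(\mu_p)=\xi+O(\delta+\eps)$ and $1/\chi_{d+1}=1/\xi_{d+1}=0$. Theorem~\ref{thm:cited}(1) and summation by parts give
$$
\dimh(\pi_*\mu_p)=\sum_{j=1}^d\Bigl(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Bigr)\frac{I_j}L\ge\sum_{j=1}^d\Bigl(\frac1{\xi_j}-\frac1{\xi_{j+1}}\Bigr)J_j(z)-O(\delta+\eps).
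$$
The last sum equals $\fd(z)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:birkhoff} and \ref{thm:lyapunov}]
We work in case (S). Let $g\colon\ZZ\to\R$ be continuous. Covering $\ZZ$ by finitely many small balls and using the definition of $\fh$, we get
$$
\limsup_{n\to\infty}\tfrac1n\log\max_W\sum_{\iii\in W}e^{ng(z(\iii))}=\max_\Omega(\fh+g),
$$
where $W\subset\Sigma_n$ ranges over the admissible sets. Moreover, $S_n\Phi=n\int\Phi\dd\mu_\iii+o(n)$ on $[\iii]$, uniformly in $\iii\in\Sigma_n$. So in both theorems the infimum over $q$ equals
$$
\inf_q\max_{z=(\mu,\xi)\in\Omega}\bigl\{\fh(z)-\la s'(s),\xi\ra+\la q,\Psi(z)-\alpha\ra\bigr\}.
$$
By Proposition~\ref{prop:concave}, the function
$$
e_s(\alpha)=\max_{z=(\mu,\xi)\in\KK_\alpha}\{\fh(z)-\la s'(s),\xi\ra\}
$$
is concave and upper semicontinuous on $\Psi(\Omega)$. By the Fenchel--Moreau theorem, it equals the infimum above at every point of $\Psi(\Omega)$. Since $e_s(\alpha)\ge0$ if and only if $s\le\max_{\KK_\alpha}\fd$, the pressure formulas follow from \eqref{eq:level}.

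If $\mu$ is ergodic, then $\dimh(\pi_*\mu)\le\fd(z(\mu))$ by Proposition~\ref{prop:upper}. By upper semicontinuity, the limit in $\eps$ is therefore at most $\max_{\KK_\alpha}\fd$. Proposition~\ref{prop:approx} and Theorem~\ref{thm:bern} give the reverse inequality, and Proposition~\ref{prop:exact} covers $\eps=0$.

Finally, $e_s$ is continuous in the relative interior of $\Psi(\Omega)$, and on all of $\Psi(\Omega)$ if this set is an interval. As $e_s(\alpha)$ is strictly decreasing in $s$, the function $\alpha\mapsto\sup\{s\in[0,d]:e_s(\alpha)\ge0\}$ is continuous at the same points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:esc}]
We work in case (E), where the previous proof gives the formulas with $P$. We claim that every $\mu\in\MM_\sigma(\Sigma)$ satisfies $z(\mu)\in\Omega$ and
\begin{equation}\label{eq:lyap}
\fd(z(\mu))=\diml(\mu)=\max\{\fd(\mu,\xi):(\mu,\xi)\in\Omega\}.
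\end{equation}
For ergodic $\mu$, the Shannon--McMillan--Breiman theorem gives $\fh(z(\mu))\ge h(\mu)$. This extends to all invariant measures by the ergodic decomposition and Jensen's inequality, since $\fh$ is concave and upper semicontinuous.

Conversely, let $z=(\mu,\xi)\in\Omega$. If $p$ is uniform on $\Sigma_n(z,\eps)$, then $h(\mu_p)=\frac1n\log\#\Sigma_n(z,\eps)$ and $\mu_p$ is within $\eps+O(1/n)$ of $\mu$. So $\fh(z)\le h(\mu)$ by the upper semicontinuity of entropy. Also, the submultiplicativity of $\fii^s$ gives
$$
\tfrac1n\log\fii^s(\iii)\le\tfrac1m\int\log\fii^s(\jjj|_m)\dd\mu_\iii(\jjj)+O(m/n)
$$
for $\iii\in\Sigma_n$ and $m\le n$. Hence $\la s'(s),\xi\ra\ge\la s'(s),\chi(\mu)\ra$ for all $s$, and \eqref{eq:lyap} follows.

By \eqref{eq:lyap}, the suprema of $\diml(\mu)$ lie between the corresponding suprema of $\dimh(\pi_*\mu)$ over ergodic measures and of $\fd$. This proves the first assertion. The formula for $E_\Phi(\alpha)$ follows from \eqref{eq:level} and \eqref{eq:lyap}. The formula for $G_\mu$ follows in the same way, because $G_\mu=\{\iii:\acc(\iii)\subset\{\mu\}\times\R^d\}$.

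It remains to treat $h=\htop(E_\chi(\alpha))$. For large $n$, at most $\exp(n(\max_{\KK_\alpha}\fh+\eps))$ words of length $n$ have their state in a small neighbourhood of $\KK_\alpha$. Hence $h\le\max_{\KK_\alpha}\fh$, and $\fs(h,\alpha)\le\dimh(\pi E_\chi(\alpha))$ by \eqref{eq:level}. Conversely, suppose that $h<h_*<\la s'(s),\alpha\ra$. The set $E_\chi(\alpha)$ is a countable union of sets on which $\fii^s(\iii|_n)\le e^{-nh_*}$ from some $n$ on. Each of them can be covered by arbitrarily long cylinders with $\sum e^{-|\iii|h_*}\le1$, and so with $\sum\fii^s(\iii)\le1$. Covering the ellipsoids as in Proposition~\ref{prop:upper} gives $\dimh(\pi E_\chi(\alpha))\le s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:set}]
Take $\Phi=0$. Then \eqref{eq:level} and Proposition~\ref{prop:upper} give $\dimh(X)=\dimm(X)=\max_\Omega\fd$, and Theorems \ref{thm:birkhoff} and \ref{thm:esc} give the two formulas.

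Now suppose that $\PP(\Phi)$ is not a singleton, and let $\Psi(\mu,\xi)=\int\Phi\dd\mu$. Let $z$ maximize $\fd$ on $\Omega$, and choose $z_*\in\Omega$ with $\Psi(z_*)\ne\Psi(z)$. If $\KK$ is the segment from $z$ to $(1-\delta)z+\delta z_*$, then $G(\KK)\subset D_\Phi$. By concavity, $\fh\ge(1-\delta)\fh(z)$ on $\KK$. Theorem~\ref{thm:sat} thus gives $\dimh(\pi D_\Phi)\ge\fd(z)-O(\delta)$, and we let $\delta\downarrow0$.
\end{proof}

\end{document}
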